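\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{teo}[lema]{Theorem}
\newtheorem{preg}[lema]{Question}
\newtheorem{coro}[lema]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lema]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title[Random presentation complexes]{Random presentation complexes and the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random presentation complex has the fixed point property at every density $0<d<1/2$ and lacks it above $1/2$. Thus the two-dimensional polyhedra sought by R.H. Bing in 1969 are typical. The main step is a rigidity theorem for Gromov's random groups: at every density $0<d<1/2$, each endomorphism is trivial or inner.
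\end{abstract}

\maketitle

\section{Introduction}

The first of the twelve questions in R.H. Bing's survey \cite{Bing} asks for a compact two-dimensional polyhedron of even Euler characteristic with the \textit{fixed point property}, that is, one in which every continuous self-map fixes a point. In this paper we show that such polyhedra are obtained by choosing a group presentation at random.

For a compact connected two-dimensional polyhedron $X$, homology settles the fixed point property in two cases. If $X$ is rationally acyclic, the Lefschetz theorem applies. If $H_1(X;\Q)\neq 0$, then $X$ retracts onto a circle. In the remaining case $H_1(X)$ is finite and $H_2(X)\neq 0$. Barmak and Sadofschi Costa \cite{BS} proved that the property then fails if $\pi_1(X)$ is abelian or has trivial Schur multiplier. Sadofschi Costa \cite{SC} answered Bing's question with the presentation complex of a group of order $243$, whose endomorphisms he examined by computer. This leaves open whether such spaces are exceptions or the rule.

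\begin{preg}\label{Q1}
Does a typical presentation complex have the fixed point property?
\end{preg}

We use Gromov's density model \cite{Gromov}. Fix $m\geq 2$ and $0<d<1$, and put $q=2m-1$. For each $\ell$ fix an integer $N=q^{d\ell}+O(1)$. A \textit{random presentation at density $d$} is
$$\PP=\langle x_1,\ldots ,x_m\mid r_1,\ldots ,r_N\rangle ,$$
where the $r_i$ are independent and uniformly distributed among the cyclically reduced words of length $\ell$. We write $G$ for its group and $X_\PP$ for its presentation complex. A statement holds \textit{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$.

Corollary \ref{Threshold} answers Question \ref{Q1}: a.a.s. $X_\PP$ has the fixed point property if $d<1/2$, and a.a.s. it does not if $d>1/2$. Below density $1/2$ the complex is aspherical, so its self-maps are governed by the following question.

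\begin{preg}\label{Q2}
What are the endomorphisms of a random group?
\end{preg}

Kapovich, Schupp and Shpilrain \cite{KSS} proved that a generic one-relator group has no outer automorphisms. At density $0<d<1/2$, Dahmani, Guirardel and Przytycki \cite{DGP} proved that $G$ does not split, which implies that $\mathrm{Out}(G)$ is finite. Theorem \ref{Main} answers Question \ref{Q2} in this whole range: a.a.s. every endomorphism of $G$ is trivial or inner. In particular $\mathrm{Out}(G)=1$, and every self-map of $X_\PP$ is homotopic to a constant or to the identity. To our knowledge this is new. The proof needs exponentially many relators. It does not cover a bounded number of relators, nor the critical density $1/2$.

Two ideas come from earlier work. Section \ref{SBound} uses the principle of \cite{DGP} that the relators meet every large set of words defined by local conditions. The counting of faces by multiplicity in Lemma \ref{Detect} is taken from Ollivier's proof of Gromov's density theorem \cite{Ollivier}.

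\section{Rigid groups}

\begin{defi}
A group is \textit{rigid} if each of its endomorphisms is trivial or is an inner automorphism.
\end{defi}

As in \cite{SC}, information on endomorphisms is turned into fixed points by the Lefschetz theorem.

\begin{teo}\label{Criterion}
Let $X$ be a compact connected aspherical polyhedron with $\chi(X)\neq 0$ whose fundamental group $G$ is rigid and nonabelian. Then every compact polyhedron homotopy equivalent to a finite power $X^j$ has the fixed point property.
\begin{proof}
It suffices to show that $L(f)\neq 0$ for every $f:X^j\to X^j$. A homomorphism $G^j\to G$ is trivial or inner on each factor. Since $G$ is nonabelian, it is nontrivial on at most one factor. By asphericity we may therefore assume that
$$f(y_1,\ldots ,y_j)=(y_{\pi(1)},\ldots ,y_{\pi(j)}),$$
where $\pi:\{1,\ldots ,j\}\to\{0,\ldots ,j\}$ and $y_0$ is the base point. Let $Y=f^j(X^j)$. The map $f$ is nilpotent on $H_*(X^j,Y)$, so $L(f)=L(f|_Y)$. The space $Y$ is a product of copies of $X$, one for each periodic point of $\pi$, and $f|_Y$ permutes the factors. Hence $L(f)=\chi(X)^c\neq 0$, where $c$ is the number of cycles of $\pi$.
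\end{proof}
\end{teo}

The only result about random groups that we use is the following.

\begin{teo}[Gromov {\cite[9.B]{Gromov}}, Ollivier {\cite[I.2 and I.3]{Ollivier}}, \cite{Ollivier2}]\label{GO}
If $d>1/2$, a.a.s. $G$ has order at most $2$. If $d<1/2$, there are $\beta>0$ and $\delta=O(\ell)$ such that a.a.s.:
\begin{enumerate}
\item every reduced van Kampen diagram with $f$ faces has boundary length at least $\beta\ell f$;
\item $X_\PP$ is aspherical and $G$ is torsion-free;
\item the Cayley graph of $G$ is $\delta$-hyperbolic.
\end{enumerate}
\end{teo}

By (1), no nonempty reduced word of length less than $\beta\ell$ is trivial in $G$. In particular $G$ is nonabelian. Our main result, proved in Sections \ref{SWords} to \ref{SProof}, is:

\begin{teo}\label{Main}
If $0<d<1/2$, then a.a.s. $G$ is rigid.
\end{teo}

\begin{coro}\label{Threshold}
If $0<d<1/2$, then a.a.s. $X_\PP$ has the fixed point property, and so does every compact polyhedron homotopy equivalent to a finite power of $X_\PP$. If $1/2<d<1$, then a.a.s. $X_\PP$ lacks the fixed point property.
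\begin{proof}
For large $\ell$ we have $\chi(X_\PP)=1-m+N>1$. The first statement follows from Theorems \ref{Criterion}, \ref{GO} and \ref{Main}. If $d>1/2$, then a.a.s. $H_2(G)=0$ while $H_2(X_\PP;\Q)\neq 0$. By \cite[Theorem 3.4]{BS}, a compact two-dimensional polyhedron with these two properties does not have the fixed point property.
\end{proof}
\end{coro}

\begin{coro}
If $0<d<1/2$ and $N-m$ is odd, then a.a.s. $X_\PP$ is a compact two-dimensional polyhedron with the fixed point property and even Euler characteristic.
\end{coro}

The proof of Theorem \ref{Main} has three steps. We first show that an endomorphism $\varphi$ is determined, up to conjugation, by words of length $O(\ell)$. So little data can reveal only boundedly many relators, and this forces a diagram for $\varphi(r_i)$ to use only those relators and $r_i$ itself. Finally, if $r_i$ is seldom needed then $\varphi$ is trivial, and if it is often needed then $\varphi$ is inner.

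\section{Random words}\label{SWords}

Let $F$ be the free group on $x_1,\ldots ,x_m$. A \textit{letter} is a generator or its inverse. Let $S_j$ be the set of reduced words of length $j\geq 1$. Since $|S_j|=2mq^{j-1}$, we have
\begin{equation}\label{Three}
|S_{h+i+j}|\geq \tfrac12\, |S_h|\,|S_i|\,|S_j| .
\end{equation}

\begin{lema}\label{Cosets}
For every $\eta>0$ there is $j_0$ with the following property. If $j\geq j_0$ and a right coset of a subgroup $E\leq F$ contains at least $\eta|S_j|$ elements of $S_j$, then $E$ has finite index.
\begin{proof}
Suppose $E$ has infinite index. Let $T_j$ be the operator on square-summable functions on $E\backslash F$ which averages the right translates by $S_j$, and let $e$ be the indicator function of the point $E$. The proportion of $S_j$ lying in a given coset is a value of $T_je$. So it suffices to show that $\|T_je\|\to 0$ uniformly in $E$.

The operator $T_1$ is self-adjoint of norm at most $1$, and $2m\,T_1T_j=T_{j-1}+q\,T_{j+1}$, where $T_0=1$. Thus $T_j=p_j(T_1)$ for polynomials $p_j$ independent of $E$. For $\lambda\in[-1,1]$ let $z,z'$ be the roots of $qz^2-2m\lambda z+1$, with $|z'|\leq |z|$. Then $|z'|\leq q^{-1/2}$ and $|z|\leq 1$, and $|z|<1$ if $|\lambda|<1$. The recurrence gives
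$$p_{j+1}(\lambda)-z'p_j(\lambda)=z^j(\lambda-z').$$
Hence $|p_j|\leq 5$ on $[-1,1]$, and $p_j\to 0$ uniformly on compact subsets of $(-1,1)$.

Let $f$ be the spectral projection of $e$ to $\{|\lambda|>1-\varepsilon\}$, and put $\theta=\|f\|^2=f(E)$. Summing over cosets $x$ and letters $s,s'$,
$$\frac{1}{8m^2}\sum |f(x)-f(xss')|^2=\langle (1-T_1^2)f,f\rangle\leq 2\varepsilon .$$
So $|f(x)-f(xss')|\leq 4m\sqrt{\varepsilon}$. The Schreier graph contains an infinite simple ray starting at $E$, and $f\geq \theta/2$ on at least $\theta/(8m\sqrt\varepsilon)$ of its vertices. As $\|f\|^2=\theta$, we get $\theta^2\leq 32m\sqrt\varepsilon$. The result now follows from
$$\|T_je\|^2\leq 25\,\theta+\max_{|\lambda|\leq 1-\varepsilon}p_j(\lambda)^2$$
by taking first $\varepsilon$ small and then $j$ large.
\end{proof}
\end{lema}

From now on $0<d<1/2$ and $\ell$ is large. A \textit{constant} is a positive number depending only on $m$ and $d$. We enlarge $\delta$ to a positive integer, still $O(\ell)$, such that in Theorem \ref{GO} geodesic triangles are $\delta$-slim and Gromov products satisfy
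\begin{equation}\label{Hyp}
(x|z)_p\geq \min\{(x|y)_p,(y|z)_p\}-\delta .
\end{equation}

Let $\Omega\subseteq S_\ell$ be the set of cyclically reduced words and $\mu$ the uniform probability on $\Omega$. We have $|\Omega|\geq |S_\ell|/2$. In a uniform element of $S_\ell$ each letter, given the preceding ones, takes any particular value with probability at most $1/q$. Therefore:

\begin{itemize}
\item[$(*)$] If the letters in $h$ given positions are each prescribed as a function of the preceding letters, the words obeying these prescriptions have $\mu$-measure at most $2q^{-h}$.
\end{itemize}

Put
$$\tau=\tfrac12\min\{d,\tfrac12-d\},\qquad t=\lceil q^{\tau\ell}\rceil\leq N .$$
For $Y\subseteq\Omega$ let $\nu(Y)$ be the proportion of indices $i\leq t$ with $r_i\in Y$.

\begin{lema}\label{Sample}
For each $\ell$ let $\mathcal{Y}$ be a family of subsets of $\Omega$, not depending on the relators, with $\log|\mathcal{Y}|\leq q^{\tau\ell/2}$. Then a.a.s. $|\nu(Y)-\mu(Y)|\leq q^{-\tau\ell/5}$ for all $Y\in\mathcal{Y}$.
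\begin{proof}
By Hoeffding's inequality, a given $Y$ fails with probability at most $2\exp(-2q^{3\tau\ell/5})$. Add over $\mathcal{Y}$.
\end{proof}
\end{lema}

Let $k$ be the largest even integer not exceeding $\ell\min\{\tau/20,\beta/10\}$, and let $n=\lfloor \ell/k\rfloor$. Then $n\geq 4$ and $n$ is bounded by a constant. We cut each $r\in\Omega$ as
$$r=a_1a_2\cdots a_n,\qquad a_1,\ldots ,a_{n-1}\in S_k,\quad a_n\in S_{k'},$$
where $k\leq k'<2k$. The elements of $S_k\cup S_{k'}$ are called \textit{blocks}. Let $F_0$ be the subgroup of words of even length if $\ell$ is even, and let $F_0=F$ if $\ell$ is odd. All blocks lie in $F_0$.

A subset of $\Omega$ is \textit{local} if it is defined by imposing, for each $i\leq n-2$, an arbitrary condition on the subword $a_ia_{i+1}a_{i+2}$. These subwords are shorter than $4k\leq\tau\ell/5$, so Lemma \ref{Sample} applies to the family of all local sets. Note that $(n-2)k>\ell-3k$ and $3k\leq 3\tau\ell/20$. Hence, for any constant $\eta$, a.a.s.:

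\begin{itemize}
\item[$(**)$] Every local set with at least $\eta|S_k|^{n-2}$ elements contains a relator.
\end{itemize}

\section{Bounding an endomorphism}\label{SBound}

If $\varphi$ is an endomorphism of $G$ and $g\in F$, we write $\varphi(g)$ for the image of the class of $g$.

\begin{prop}\label{Bound}
There is a constant $C$ for which the following holds a.a.s. Every endomorphism $\varphi$ of $G$ can be composed with an inner automorphism so that $\varphi(g)$ has word length at most $C\ell$ for all $g\in F_0$ of length at most $\ell$.
\begin{proof}
Let $F$ act on the Cayley graph of $G$ by $g\cdot y=\varphi(g)y$, and denote distances by $|y-y'|$. Choose a vertex $o$ minimizing the integer $\sum_{a\in S_k}|o-a\cdot o|$. After conjugating $\varphi$ we may assume $o=1$. Put $\|g\|=|o-g\cdot o|$ and $\rho=100\delta$. Gromov products are based at $o$ unless otherwise indicated. Call $a\in S_k$ \textit{long} if $\|a\|>10\rho$, and \textit{short} otherwise.

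\smallskip
\textit{Step 1. For every vertex $p$, the set $V$ of long $a\in S_k$ with $(a\cdot o\,|\,p)\geq\rho$ has at most $0.52\,|S_k|$ elements.}

We may assume $|o-p|\geq\rho$. Let $y$ be the vertex at distance $\rho$ from $o$ on a geodesic to $p$. We always have $|y-a\cdot y|\leq\|a\|+2\rho$. If $a\in V$, then $(a\cdot o\,|\,y)\geq\rho-\delta$ by \eqref{Hyp}, so
$$|y-a\cdot o|\leq\|a\|-\rho+2\delta\qquad\text{and}\qquad |y-a\cdot y|\leq \|a\|+2\delta .$$
The second inequality also holds if $a^{-1}\in V$. Suppose both $a$ and $a^{-1}$ lie in $V$. Since $(a^{-1}\cdot y\,|\,a^{-1}\cdot o)\geq\|a\|-\rho\geq\rho$, we get $(a^{-1}\cdot y\,|\,y)\geq\rho-2\delta$, and therefore
$$|y-a\cdot y|\leq |y-a\cdot o|-\rho+4\delta\leq\|a\|-2\rho+6\delta .$$
In all cases
$$|y-a\cdot y|\leq\|a\|+2\rho-(2\rho-4\delta)\big(1_V(a)+1_V(a^{-1})\big).$$
Adding over $S_k$ and using the minimality of $o$, we obtain $|V|/|S_k|\leq \rho/(2\rho-4\delta)<0.52$.

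\smallskip
\textit{Step 2. At least one fifth of the elements of $S_k$ are short.}

Call a sequence $b_1,\ldots ,b_j$ of long elements \textit{straight} if $(b_i^{-1}\cdot o\,|\,b_{i+1}\cdot o)<\rho$ for all $i$. The product of a straight sequence is nontrivial in $G$. Indeed, put $y_i=b_1\cdots b_i\cdot o$. If $(y_0|y_i)_{y_{i-1}}<\rho+\delta$, then $(y_0|y_{i-1})_{y_i}>9\rho-\delta$, and \eqref{Hyp} gives $(y_0|y_{i+1})_{y_i}<\rho+\delta$. By induction this holds for all $i$, so $|y_0-y_i|$ is strictly increasing.

Suppose that less than one fifth of $S_k$ is short. By Step 1 there are long $b_1,b_1'$ with $(b_1\cdot o\,|\,b_1'\cdot o)<\rho$. Again by Step 1, a straight sequence whose product is a reduced word can be extended by one term, keeping both properties, in at least
$$(1-0.2-0.52-0.25)\,|S_k|=0.03\,|S_k|$$
ways. So there are at least $(0.03\,|S_k|)^{n-2}/2m$ such sequences $b_1,\ldots ,b_{n-1}$ which start with the chosen $b_1$ and end in a common letter. The same holds for $b_1'$. By avoiding two letters at each end, we can choose $x\in S_{k'}$ so that all the resulting words
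$$(b_1\cdots b_{n-1})^{-1}x\qquad\text{and}\qquad (b_1'\cdots b_{n-1}')^{-1}x$$
are cyclically reduced. The words of each of these two kinds form a local set, which contains a relator by $(**)$. For two such relators, the straight sequence $b_{n-1}^{-1},\ldots ,b_1^{-1},b_1',\ldots ,b_{n-1}'$ has trivial product in $G$. This is a contradiction.

\smallskip
\textit{Step 3. Conclusion.}

Given a letter $s$, let $\alpha$ be the proportion of elements of $S_k$ which are short and do not begin with $s$. By inversion, $\alpha$ is also the proportion of those which are short and do not end with $s^{-1}$. At most $1/12$ of $S_k$ begins with $s$ and ends with $s^{-1}$. So $1/5\leq 2\alpha+1/12$, and $\alpha\geq 1/20$.

Thus there are at least $(|S_k|/20)^{n-1}$ reduced products of $n-1$ short elements. A proportion at least $1/(2m)^2$ of them have the same first letter and the same last letter. By $(**)$ there are then letters $s_0,s_1$ such that every $x\in S_{k'}$ which neither begins with $s_0$ nor ends with $s_1$ occurs in a relator $a_1\cdots a_{n-1}x$ with all $a_i$ short. For these $x$ we have $\|x\|\leq R$, where $R=10n\rho$.

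Let $z$ be a nonempty reduced word of even length at most $k$ which neither begins with $s_0$ nor ends with $s_0^{-1}$. Write $z=uv^{-1}$ with $|u|=|v|$. There is a word $e$ such that $ue$ and $ve$ lie in $S_{k'}$ and do not end with $s_1$. Hence $\|z\|\leq 2R$. For an arbitrary nonempty reduced word $z$ of even length at most $k-4$, choose letters $s,s'\neq s_0^{\pm1}$ such that $s^2zs'^2$ is reduced. The previous case applies to $s^2$, $s'^2$ and $s^2zs'^2$, so $\|z\|\leq 6R$.

Every word of even length at most $2\ell$ is a product of boundedly many such words, and $R=O(\ell)$. This proves the proposition for $g$ of even length. If $\ell$ and the length of $g$ are both odd, use $\|g\|=\|gr_1\|$.
\end{proof}
\end{prop}

\section{Detecting relators}\label{SDetect}

Fix a constant $B$ with $B\ell\geq 2C\ell+12\delta$, and a constant integer $A$ with $A\geq n$ and $A\geq nB/\beta$.

A van Kampen diagram is a finite contractible planar complex. Each face carries an \textit{index} $i$, and its boundary reads $r_i$ from a base vertex, in one of the two directions. Each edge has two \textit{sides}. A side is either a position in the relator of a face or a position in the boundary word. The diagram is \textit{reduced} if no edge has two sides with the same index and the same position. A diagram with the least number of faces for a given boundary word is reduced.

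We call a diagram \textit{small} if it is reduced, it has at most $A$ faces, and its boundary word is given as a concatenation of at most $A$ reduced words. In a small diagram, mark the endpoints of these words, the base vertices of the faces and the vertices of degree at least $3$. Every vertex of degree $1$ is an endpoint of one of the words. Since the $1$-skeleton has first Betti number at most $A$, there are at most $3A$ vertices of degree at least $3$. So there are at most $5A$ marked vertices, and they cut the $1$-skeleton into at most $6A$ \textit{arcs}. Along an arc, each side runs through consecutive positions of a single word.

\begin{defi}
A \textit{repetition} in a word $W$ is an interval of positions together with a map $p\mapsto p'=c+\epsilon p$, where $\epsilon=\pm1$, such that $p'<p$ and $W_p=W_{p'}^{\epsilon}$ for every $p$ in the interval.

Let $I\subseteq\{1,\ldots ,N\}$ and let $i_1,\ldots ,i_j$ be distinct indices outside $I$, with $1\leq j\leq A$. A word $w$ \textit{detects} $(i_1,\ldots ,i_j)$ \textit{over} $I$ if, in the concatenation
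$$w\ \Big(\prod_{i\in I}r_i\Big)\ r_{i_1}\cdots r_{i_j},$$
at least half of the last $j\ell$ positions can be covered by at most $12A$ repetitions. Here no cancellation is performed, and $I$ is taken in increasing order.
\end{defi}

Suppose that $|I|\leq\ell$, and that $w$ has length $\ell^{O(1)}$ and depends only on the relators with index in $I$. There are $\ell^{O(1)}$ choices for the intervals and their maps. So by $(*)$, conditionally on those relators,
\begin{equation}\label{Cost}
\Pr\big(w\text{ detects }(i_1,\ldots ,i_j)\text{ over }I\big)\leq \ell^{O(1)}q^{-j\ell/2}.
\end{equation}

Let $G_I$ be the quotient of $F$ by the relators with index in $I$.

\begin{lema}\label{Detect}
In each of the following cases, $w$ detects some sequence of indices over $I$.
\begin{enumerate}
\item There is a small diagram with boundary word $w$ having a face whose index is not in $I$.
\item The word $w$ is geodesic in $G_I$, and there is a small diagram with boundary word $wv^{-1}$, where $v$ is reduced and $|v|<|w|$.
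\end{enumerate}
\begin{proof}
Let $D$ be the diagram. In case (1) let $v$ be the empty word. Call a face \textit{new} if its index is not in $I$. In both cases there are new faces. A side of a new face is \textit{paired} if the opposite side belongs to a new face, \textit{free} if the opposite side belongs to $v$, and \textit{tied} otherwise. Group the new faces into components by adjacency along edges. We claim that some component $U$ has at least as many tied sides as free sides.

In case (1) there are no free sides. Suppose the claim fails in case (2). Then every component has a free side. Remove from $D$ the interiors of the new faces and of all edges with a paired or free side. The remaining complex $D'$ contains the path $w$. Its complement in the plane is connected, so its components are simply connected. Consider the mod $2$ chain obtained by adding to the path $v$ the boundaries of all new faces. It is supported in $D'$, and the number of its edges is at most
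$$|v|-\#\{\text{free sides}\}+\#\{\text{tied sides}\}\leq |v| .$$
It has the same boundary as $w$, so $D'$ contains a path of length at most $|v|$ joining the endpoints of $w$. This path is homotopic to $w$ in $D'$, hence represents the same element of $G_I$. As $w$ is geodesic in $G_I$, this is a contradiction, and the claim follows.

Let $i_1,\ldots ,i_h$ be the indices occurring in $U$, ordered so that the numbers $f_1,\ldots ,f_h$ of faces of $U$ carrying them do not increase. Order the pairs (index, position) as in the word $r_{i_1}\cdots r_{i_h}$. Since $D$ is reduced, two opposite paired sides give different pairs. Call a side of a face of $U$ \textit{forced} if it is tied, or if it is the later of two opposite paired sides. By the claim, at least half of the sides of the faces of $U$ are forced.

For each $e\leq h$ choose a face of $U$ with index $i_e$ having the largest number $\kappa_e$ of forced sides. With $f_{h+1}=0$, we have
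$$0\leq\sum_{e=1}^h f_e\,(\kappa_e-\ell/2)=\sum_{j=1}^h(f_j-f_{j+1})\sum_{e=1}^j(\kappa_e-\ell/2).$$
Hence $\kappa_1+\cdots+\kappa_j\geq j\ell/2$ for some $j$. Opposite to a forced side of the $e$-th chosen face lies a position of $w$, of a relator with index in $I\cup\{i_1,\ldots ,i_{e-1}\}$, or an earlier position of $r_{i_e}$. On either side of an arc the forced positions form an interval, and so give a repetition. There are at most $6A$ arcs, so $w$ detects $(i_1,\ldots ,i_j)$ over $I$.
\end{proof}
\end{lema}

Fix a basis of $F_0$ consisting of words of length at most $2$. Let $\Psi$ be the set of homomorphisms $\psi:F_0\to F$ sending each basis element to a word of length at most $C\ell$. Then $|\Psi|=e^{O(\ell)}$. Given $\psi\in\Psi$, a set of indices $I$ and a block $a$, let $w(a)=w_{\psi,I}(a)$ be the lexicographically first among the shortest words equal to $\psi(a)$ in $G_I$. It has length $O(\ell^2)$. For $r=a_1\cdots a_n\in\Omega$ put
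$$W(r)=W_{\psi,I}(r)=w(a_1)\cdots w(a_n).$$

\begin{prop}\label{Closed}
There is a constant $M$ for which the following holds a.a.s. For every $\psi\in\Psi$ there is a set $I$ of at most $M$ indices such that:
\begin{enumerate}
\item for every block $a$, every subword of $w_{\psi,I}(a)$ of length at most $B\ell$ is geodesic in $G$;
\item for every $i\leq t$, every face of a small diagram with boundary word $W_{\psi,I}(r_i)$ has its index in $I\cup\{i\}$.
\end{enumerate}
\begin{proof}
Fix $\psi$. An \textit{enlargement} of $I$ is one of the following two operations.
\begin{itemize}
\item Add to $I$ a sequence of indices detected over $I$ by a subword of some $w_{\psi,I}(a)$.
\item Add to $I$ an index $i\leq t$ and a sequence of indices detected over $I\cup\{i\}$ by $W_{\psi,I}(r_i)$.
\end{itemize}
If (2) fails, an enlargement is possible by Lemma \ref{Detect}(1). Suppose (1) fails. Then a subword $w$ of length at most $B\ell$, which is geodesic in $G_I$, equals in $G$ a shorter reduced word $v$. By Theorem \ref{GO}, a minimal diagram for $wv^{-1}$ has at most $2B/\beta\leq A$ faces. So an enlargement is possible by Lemma \ref{Detect}(2).

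It is therefore enough to find a constant $J$ such that a.a.s. no $\psi$ admits $J$ consecutive enlargements starting from the empty set. We can then take $M=J(A+1)$.

An enlargement is specified by a block and the endpoints of a subword, or by an index $i\leq t$, together with the detected sequence. As there are at most $t$ blocks, there are at most $\ell^{O(1)}tN^j$ specifications with a sequence of length $j$. Fix the specifications of $J$ consecutive enlargements. Whether those preceding a given one occur depends only on the relators with index in the current set $I$. Condition on these relators, and on $r_i$ for an enlargement of the second kind. The given enlargement then occurs with probability bounded as in \eqref{Cost}. Multiplying these bounds and adding over all specifications, we see that the expected number of sequences of $J$ enlargements is at most
$$\Big(\ell^{O(1)}\,t\sum_{j=1}^A\big(Nq^{-\ell/2}\big)^j\Big)^J\leq q^{-J\tau\ell/2}.$$
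Here we used $\frac12-d\geq 2\tau$. Since $|\Psi|=e^{O(\ell)}$, a large enough constant $J$ works.
\end{proof}
\end{prop}

\section{Endomorphisms of random groups}\label{SProof}

In a torsion-free hyperbolic group the centralizer of a nontrivial element is cyclic (see \cite[III.$\Gamma$.3.10]{BH}). Consequently $g^j=h^j$ with $j\geq 1$ implies $g=h$. The next lemma recognizes inner automorphisms.

\begin{lema}\label{Inner}
Suppose that $\ell$ is large and that $G$ satisfies (1), (2) and (3) of Theorem \ref{GO}. Let $\varphi$ be an endomorphism of $G$, and let $\Gamma,\Gamma'\subseteq G$ have at most $\ell^3$ elements each. If the set $Z$ of words $a\in S_k$ with $\varphi(a)\in\Gamma a\Gamma'$ has at least $|S_k|/16$ elements, then $\varphi$ is inner.
\begin{proof}
For each $a\in Z$ choose $\gamma_a\in\Gamma$ and $\gamma'_a\in\Gamma'$ with $\varphi(a)=\gamma_a\,a\,\gamma'_a$. Let $h=\lfloor k/3\rfloor$. Choose $b,c\in S_h$ and $x,\bar x\in S_{k-2h}$ uniformly and independently, and put $a=bxc$ and $\bar a=b\bar xc$. By \eqref{Three}, $a\in Z$ with probability at least $2^{-5}$. By the Cauchy--Schwarz inequality, $a$ and $\bar a$ both lie in $Z$ with probability at least $2^{-10}$. In that case
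\begin{equation}\label{Quot}
\varphi(bx\bar x^{-1}b^{-1})=\gamma_a\,bx\,(cyc^{-1})\,\bar x^{-1}b^{-1}\,\gamma_{\bar a}^{-1},\qquad\text{where } y=\gamma'_a(\gamma'_{\bar a})^{-1}.
\end{equation}

Fix $b,x,\bar x$ and the values of $\gamma_a,\gamma_{\bar a},\gamma'_a,\gamma'_{\bar a}$, and assume $y\neq 1$. Then \eqref{Quot} prescribes $cyc^{-1}$. If $c_0\in S_h$ is one solution, the elements $c_0^{-1}c$, for $c\in S_h$ a solution, centralize $y$ and so commute with each other in $G$. Their commutators have length at most $8h<\beta\ell$, so they commute in $F$. They therefore lie in a cyclic subgroup of $F$, which has at most $4h+1$ elements of length at most $2h$. Thus the probability that $a,\bar a\in Z$ and $\gamma'_a\neq\gamma'_{\bar a}$ is at most $\ell^{12}(4h+1)/|S_h|$, which tends to $0$. The same argument, applied to $\bar a^{-1}a$ with the roles of $b$ and $c$ exchanged, gives the same bound for $\gamma_a\neq\gamma_{\bar a}$.

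Hence we can fix $b,\bar x,c$ so that, for a proportion at least $2^{-11}$ of the words $x$, we have $a,\bar a\in Z$, $\gamma_a=\gamma_{\bar a}$ and $y=1$. Put $\gamma=\gamma_{\bar a}$ and consider the subgroup
$$E=\{g\in F : \varphi(g)=\gamma g\gamma^{-1}\text{ in }G\}.$$
By \eqref{Quot}, all these $x$ lie in the coset $(b^{-1}Eb)\bar x$. By Lemma \ref{Cosets}, $E$ has finite index. So for each $g\in F$ there is $j\geq 1$ with $\varphi(g)^j=(\gamma g\gamma^{-1})^j$, and then $\varphi(g)=\gamma g\gamma^{-1}$.
\end{proof}
\end{lema}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $h=\lceil k/(12A)\rceil$. Given $\psi\in\Psi$ and a set $I$ of at most $M$ indices, we define two subsets of $\Omega$. The first is
$$Y_0=\{r\in\Omega : \psi(r)=1\text{ in }G_I\}.$$
The second, $Y_1$, consists of the words $r=a_1\cdots a_n$ such that, for $e=1$ or $e=3$, some subword of $a_e$ of length $h$ also occurs, possibly inverted,
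\begin{enumerate}
\item[(a)] in a relator with index in $I$, or
\item[(b)] in $w_{\psi,I}(a_j)$ for some $j\neq e$, or
\item[(c)] in $r$, in such a way that no position is matched with itself.
\end{enumerate}
There are $\ell^{O(1)}$ choices for the locations of the two occurrences. In case (a), $h$ letters are then prescribed. The same is true in case (b), as functions of the preceding letters, once $r$ is rotated so that $a_e$ comes last. This rotation preserves $\mu$. In case (c) we have $h$ equations between distinct positions, and each position appears in at most two of them. So at least $h/2$ letters are prescribed by earlier ones. By $(*)$,
$$\mu(Y_1)\leq\ell^{O(1)}q^{-h/2}\longrightarrow 0 .$$

The sets $Y_0$ and $Y_1$ depend only on $\psi$ and on a list of at most $M$ words of $\Omega$. Letting both vary arbitrarily, we obtain a family of $e^{O(\ell)}$ sets which does not depend on the relators. So a.a.s. the conclusion of Lemma \ref{Sample} holds for this family and for all local sets, and the conclusions of Theorem \ref{GO} and of Propositions \ref{Bound} and \ref{Closed} hold as well. We show that $G$ is then rigid, provided $\ell$ is large.

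Let $\varphi$ be an endomorphism, normalized as in Proposition \ref{Bound}. There is $\psi\in\Psi$ such that $\psi(g)$ represents $\varphi(g)$ for all $g\in F_0$. Take $I$ as in Proposition \ref{Closed}, and the corresponding sets $Y_0$ and $Y_1$.

\smallskip
\textit{Case 1: $\nu(Y_0)\geq 1/2$.} Then $\mu(Y_0)\geq 1/3$, so the subgroup $\{g\in F:\varphi(g)=1\}$ contains at least one sixth of $S_\ell$. By Lemma \ref{Cosets} the image of $\varphi$ is finite. Since $G$ is torsion-free, $\varphi$ is trivial.

\smallskip
\textit{Case 2: $\nu(Y_0)<1/2$.} Then $r_i\notin Y_0\cup Y_1$ for at least one third of the indices $i\leq t$. Fix such an index and write $r_i=a_1\cdots a_n$.

For every block $a$, the word $w(a)$ represents $\varphi(a)$, and by Proposition \ref{Closed}(1) it is a $12\delta$-local geodesic in $G$. Such a path is a $(2,2\delta)$-quasigeodesic \cite[III.H.1.13]{BH}. Therefore
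$$|w(a)|\leq 2C\ell+4\delta\leq B\ell .$$
The word $W(r_i)$ represents $\varphi(r_i)=1$ and has length at most $nB\ell$, so a minimal diagram $D$ for it is small. By Proposition \ref{Closed}(2), all faces of $D$ have their index in $I\cup\{i\}$. Since $r_i\notin Y_0$, some face $\sigma$ has index $i$.

The boundary of $\sigma$ is made of at most $12A$ sides of arcs. So, for $e=1$ and for $e=3$, some $h$ consecutive positions of the block $a_e$ of $\sigma$ lie along a single arc. Since $D$ is reduced and $r_i\notin Y_1$, the opposite side of this arc belongs neither to a face nor to a word $w(a_j)$ with $j\neq e$. Hence it belongs to $w(a_e)$.

Map $D$ to the Cayley complex of $G$, sending the initial vertex of $W(r_i)$ to $1$. Let $z$ be the image of the base vertex of $\sigma$. We have just shown that there are prefixes $u$, $v$, $u'$, $v'$ of $a_1$, $w(a_1)$, $a_3$, $w(a_3)$ respectively such that, in $G$,
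$$zu=v\qquad\text{and}\qquad za_1a_2u'=\varphi(a_1)\varphi(a_2)v' .$$
For $a\in S_k$ define subsets of $G$ by
$$\Gamma(a)=\{\varphi(a)^{-1}vu^{-1}a\},\qquad \Gamma'(a)=\{uv^{-1}\},$$
where $u$ ranges over the prefixes of $a$ and $v$ over the prefixes of $w(a)$. Each has at most $\ell^3$ elements. Eliminating $z$ from the two equations gives
\begin{equation}\label{Rel}
\varphi(a_2)\in\Gamma(a_1)\,a_2\,\Gamma'(a_3).
\end{equation}

The words of $\Omega$ whose first three blocks satisfy \eqref{Rel} form a local set $Y$. We have proved that $\nu(Y)\geq 1/3$, so $\mu(Y)\geq 1/4$. Thus \eqref{Rel} holds for at least one eighth of the words $a_1a_2a_3\in S_{3k}$. By \eqref{Three}, there are $a_1,a_3\in S_k$ such that it holds for at least $|S_k|/16$ words $a_2$. By Lemma \ref{Inner}, $\varphi$ is inner.
\end{proof}

\end{document}
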